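\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mah}{\mathfrak m}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tors}{tors}

\title{Exponential growth of homology torsion in regular covers of hyperbolic $3$-manifolds and of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every hyperbolic $3$-manifold of finite volume has a cofinal tower of regular finite covers along which the torsion of the first integral homology grows exponentially in the degree. The same holds for free-by-cyclic groups with exponentially growing monodromy, and their $L^2$-torsion is non-zero. The proof uses a Witten deformation that localizes the torsion at a horseshoe.
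\end{abstract}

\section{Introduction and statement of the main results}

For a finitely generated group $G$, let $\tors(G)$ be the order of the torsion subgroup of $H_1(G;\Z)$. A \emph{residual chain} is a decreasing sequence $(G_{(j)})$ of normal subgroups of finite index in $G$ with trivial intersection. It has \emph{exponential torsion growth} if
\begin{equation}\label{growth}
\liminf_{j\to\infty}\frac{\log\tors(G_{(j)})}{[G:G_{(j)}]}>0 .
\end{equation}

Let $G=\pi_1(M)$, where $M$ is a hyperbolic $3$-manifold of finite volume. L\"uck and Schick \cite{LS} showed that the $L^2$-torsion is $\rho^{(2)}(G)=-\vol(M)/6\pi$. Conjectures of Bergeron and Venkatesh \cite{BV}, L\"uck \cite{Lu13} and L\^e \cite{Le18} predict, for various classes of chains, that the quotient in \eqref{growth} tends to $\vol(M)/6\pi$. L\^e \cite{Le18} proved the upper bound.

Lower bounds have been obtained in neighbouring situations. In abelian covers the growth is governed by a Mahler measure \cite{SW,Le14,Ra}, but such towers are not residual. Bergeron and Venkatesh treated strongly acyclic coefficients, which excludes $\Z$. Sun \cite{Sun} found arbitrary prescribed torsion in finite covers. Liu \cite{Liu19} constructed towers with exponential growth that are exhausting at a base point but consist of irregular covers. In homological degree two, exponential growth occurs for right-angled Artin groups \cite{AOS}. The natural route to \eqref{growth} is the approximation of Fuglede--Kadison determinants, which Kammeyer \cite{Kam} has recently shown to fail for general groups. To our knowledge, it has remained open whether any hyperbolic $3$-manifold group has a residual chain satisfying \eqref{growth}. Our first result answers this.

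\begin{theorem}\label{A}
Let $M$ be a compact, connected, orientable, irreducible $3$-manifold with empty or toroidal boundary, whose geometric decomposition has a hyperbolic piece. Then $\pi_1(M)$ has a residual chain with exponential torsion growth.
\end{theorem}

By L\^e's upper bound, the hyperbolic piece is also necessary.

Now let $F$ be a finitely generated free group and $\Phi$ an automorphism of $F$. Here even the size of the $L^2$-torsion of $F\rtimes_\Phi\Z$ is unclear, since no volume is available to compute it. Clay showed that it vanishes when $\Phi$ grows polynomially \cite{Cl17}. He also showed that it is non-zero under a chain flare condition, which he conjectured to hold whenever $\Phi$ grows exponentially \cite{Cl21}. Our second result establishes the predicted non-vanishing, without passing through that condition.

\begin{theorem}\label{B}
For $G=F\rtimes_\Phi\Z$, the following are equivalent.
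\begin{enumerate}[label=$(\alph*)$]
\item $\Phi$ grows exponentially.
\item $\rho^{(2)}(G)\ne0$.
\item $G$ has a residual chain with exponential torsion growth.
\end{enumerate}
\end{theorem}

The implications $(b)\Rightarrow(a)$ and $(c)\Rightarrow(a)$ are due to \cite{Cl17} and \cite{AGHK}. Our chains are built for the purpose. We do not obtain the rate $\vol(M)/6\pi$, and we make no claim about congruence towers.

The Witten deformation we use has an analogue in the proof of the $L^2$-Cheeger--M\"uller theorem by Burghelea, Friedlander and Kappeler \cite{BFK}, in the form that Wa{\ss}ermann \cite{Wa} gave it for non-unitary flat bundles. There one conjugates the differential by $e^{tf}$, separates a small part from a large part, and finds that the free term of the torsion as $t\to\infty$ can be computed by comparison with a model. We deform by a multivalued function, which amounts to twisting with a non-unitary flat line bundle. The torsion then depends monotonically on $t$. The small part sits on a horseshoe of the suspension flow instead of a critical set, and the model is the element $1-u_1-\dots-u_d$ over a free group.

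The closest earlier use of such localizations is in the work of Hadari \cite{Ha} and Liu \cite{Liu20} on homological eigenvalues of finite covers. Following Fried \cite{Fr}, they study faces of the cone of homology directions, and Liu separates faces by means of virtual specialness. Their results give a non-trivial Mahler measure in some cover. We need one whose logarithm is proportional to the degree in arbitrarily deep covers. This is achieved by producing a face that carries a free group, whose finite quotients can then be prescribed.

Section 2 contains two estimates for Mahler measures. In Section 3 we introduce fibred systems and show that the groups above carry one. In Section 4 we state the main technical result, Theorem \ref{MAIN}, and deduce Theorems \ref{A} and \ref{B}. Section 5 constructs the horseshoe, Section 6 carries out the Witten deformation, and Section 7 proves Theorem \ref{MAIN}.

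\section{Mahler measures}

Let $L\cong\Z^r$ with $r\ge1$. For $0\ne\Delta\in\Z[L]$, put $\Mah(\Delta)=\int\log|\chi(\Delta)|\,d\chi$, where the integral is over the torus of unitary characters of $L$. Haar measures always have mass one. The quantity $\Mah$ is additive on products and non-negative.

If $\chi$ has prime order $p$ and $\chi(\Delta)\neq0$, let $\nu(\chi)$ be the prime-to-$p$ part of the absolute value of the norm of $\chi(\Delta)\in\Z[e^{2\pi i/p}]$. The first estimate is close to results of Dimitrov \cite{Di}. We include a proof of the form we need.

\begin{proposition}\label{primes}
Let $Y\subset L\setminus\{0\}$ be finite. Let $\Xi_p$ be a set of representatives for the Galois orbits of those characters $\chi$ of order $p$ with $\chi(\Delta)\ne0$ and $\chi(y)\ne1$ for all $y\in Y$. Then
\[
\limsup_{p\to\infty}\;p^{-r}\sum_{\chi\in\Xi_p}\log\nu(\chi)\ \ge\ \Mah(\Delta).
\]
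\end{proposition}

\begin{proof}
Fix $\epsilon>0$. For $a\in\Z^r$ put $\Delta_a(t)=\Delta(t^{a_1},\dots,t^{a_r})$. By Lawton's theorem \cite{La} we may enlarge $Y$ so that the following holds. If $a\cdot y\ne0$ for all $y\in Y$, then $\Delta_a$ has the same non-zero coefficients as $\Delta$, and $\Mah(\Delta_a)\ge\Mah(\Delta)-\epsilon$.

Let $X$ be large and let $p\in[X,2X]$ be prime. Galois orbits of characters of order $p$ correspond to lines in $\mathbb F_p^r$. By Minkowski's theorem each line is spanned by some $a\in\Z^r$ with $|a|_\infty\le p^{1-1/r}$. Discard the $O(p^{r-2})$ lines with $a\cdot y\equiv0 \bmod p$ for some $y\in Y$. For the others, $\Delta_a$ is, up to a monomial, a polynomial of degree at most $D=O(X^{1-1/r})$.

Call $(a,p)$ bad if a root of $\Delta_a$ lies within $X^{-3}$ of a primitive $p$-th root of unity. Primitive roots for different primes in $[X,2X]$ are at least $X^{-2}$ apart, so each $a$ is bad for at most $D$ primes. There are $O(X^{r-1})$ vectors $a$, and the number of primes is of order $X/\log X$. Hence for some $p$ only $o(p^{r-1})$ lines are bad.

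If $(a,p)$ is not bad, every root $\alpha$ of $\Delta_a$ satisfies
\[
|1+\alpha+\dots+\alpha^{p-1}|\ge c\,X^{-3}\max(1,|\alpha|)^{p-1}
\]
with an absolute constant $c>0$. For a primitive $p$-th root of unity $\zeta$, the norm of $\Delta_a(\zeta)$ therefore has logarithmic size at least $(p-1)\Mah(\Delta_a)-O(D\log X)$. The exponent of $p$ in this norm is the multiplicity of the root $1$ of $\Delta_a$ modulo $p$, which is at most $D$. Thus $\log\nu(\chi)\ge p(\Mah(\Delta)-\epsilon)-o(p)$ on $(1-o(1))p^{r-1}$ lines. All other terms of the sum are non-negative.
\end{proof}

The second estimate concerns the model. Its first step is Barvinok's comparison of random determinants with permanents \cite{Ba}.

\begin{proposition}\label{model}
There is an integer $d\ge2$ with the following property. Let $H$ be free on $u_1,\dots,u_d$, let $\varepsilon_i=\pm1$, and let $U_1\lhd H$ have finite index. Then there is a subgroup $U_2\lhd H$ of finite index, contained in $U_1$, such that for every unitary character $\chi$ of $U_1$,
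\begin{equation}\label{modeleq}
\int_{S^1}\log\Big|\det\Big(1-z\sum_{i=1}^d\varepsilon_i\,\big(\Ind_{U_2}^H\chi\big)(u_i)\Big)\Big|\,dz\ \ge\ [H:U_2].
\end{equation}
\end{proposition}

\begin{proof}
Let $J(\chi)$ be the left side of \eqref{modeleq} with $U_1$ in place of $U_2$. By Jensen's formula, $J(\chi)=\sum\log^+|\lambda|$, summed over the eigenvalues $\lambda$ of $\sum\varepsilon_i(\Ind_{U_1}^H\chi)(u_i)$. So $J$ is continuous.

Put $s=[H:U_1]$. A Haar-random character of $U_1$ is obtained by placing independent uniform phases on the edges of the Cayley graph of $H/U_1$. The signs and the variable $z$ can be absorbed into these phases, and we may multiply each row by a further random phase. Hence $\int J\,d\chi=\mathbb E\log|\det B|$, where $B$ is the $s\times s$ adjacency matrix of a $(d+1)$-regular bipartite multigraph with independent uniform phases on all edges.

Ullrich \cite{Ul} proved that there is an absolute constant $C$ with
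\[
\mathbb E\log\Big\|\sum\theta_jv_j\Big\|\ge\tfrac12\log\mathbb E\Big\|\sum\theta_jv_j\Big\|^2-C
\]
for independent uniform phases $\theta_j$ and vectors $v_j$ in a Hilbert space. Apply this to one row of $B$ after another, using the $L^2$-norm in the phases of the later rows. We obtain
\[
\mathbb E\log|\det B|\ge\tfrac12\log\mathbb E|\det B|^2-Cs .
\]
Now $\mathbb E|\det B|^2$ is the number of perfect matchings. By the van der Waerden bound \cite{Eg} it is at least $(d+1)^ss!/s^s\ge((d+1)/e)^s$. Fix $d$ so large that $\frac12\log((d+1)/e)-C\ge2$. Then $\int J\,d\chi\ge2s$.

Let $U_2$ be the kernel of $U_1\to H_1(U_1;\Z/l)$. The left side of \eqref{modeleq} equals $\sum_{\eta^l=1}J(\chi\eta)$. After division by $[U_1:U_2]$ this is a Riemann sum for $\int J$. It is therefore at least $s$ for large $l$, uniformly in $\chi$.
\end{proof}

\section{Fibred systems}

\subsection{Transition graphs}

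Let $G_0=F\rtimes\Z$, with projection $\varphi\colon G_0\to\Z$, where $F$ is a finitely generated free group or a closed orientable hyperbolic surface group. Represent the monodromy by a cellular self-map $f$ of an aspherical complex $\Sigma$. In the free case $\Sigma$ is a graph. In the surface case it is a graph with one $2$-cell, and we assume that $f$ preserves the attaching loop up to homotopy in the graph.

The cellular chain complex of the universal cover of the mapping torus is the cone of a chain map $1-A_*$. Here $A_q$ is the square matrix over $\Z G_0$ that records the action of $f$ on $q$-cells. Its entries are supported in $\varphi^{-1}(1)$. Each row of $A_0$ and $A_2$ has a single non-zero entry, and this entry is a group element.

The \emph{transition graph} has the edges of $\Sigma$ as vertices. It has one arrow $e\colon v\to w$ for each time $f(v)$ crosses $w$. The arrow carries a sign $\varepsilon(e)$ and a label $\lambda(e)\in\varphi^{-1}(1)$, so that $(A_1)_{vw}=\sum_{e\colon v\to w}\varepsilon(e)\lambda(e)$. Let $\Gamma$ be a strongly connected component, with vertex set $V$. The corresponding diagonal block of the block triangular matrix $A_1$ is denoted by $T$. Paths in $\Gamma$ and its covers are always directed. The label and the sign of a path are the products of those of its arrows.

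If $\varphi$ factors through a quotient $Q$ of $G_0$, let $\Gamma_Q$ be the cover of $\Gamma$ with vertex set $Q\times V$ and arrows $(g,v)\to(g\lambda(e),w)$. The group $Q$ acts freely on it from the left. A \emph{line} is a bi-infinite path. Since $\varphi$ increases by one along each arrow, the stabilizer of a line is trivial or infinite cyclic.

A closed path in $\Gamma$ is \emph{isolated} if the following holds for each line $\ell\subset\Gamma_{G_0}$ over it: no non-trivial element of $G_0$ preserves both $\ell$ and another line.

\begin{dfn}\label{system}
A \textbf{fibred system} $\mathcal D=(G,G_0,f,\Gamma)$ consists of data as above and a group $G$ containing $G_0$ with finite index, such that:
\begin{enumerate}[label=$(S_\arabic*)$]
\item $G$ is torsion-free, residually finite, and hyperbolic relative to a finite, possibly empty, family of proper subgroups. The induced peripheral subgroups of $G_0$ have the form $F_j\rtimes\Z$, with $F_j\le F$ finitely generated.
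\item $\Gamma$ has infinitely many primitive closed paths, and all but finitely many of them are isolated.
\item For some $v\in V$, the labels of the loops at $v$ do not all lie in one parabolic subgroup.
\end{enumerate}
\end{dfn}

\begin{proposition}\label{examples}
The groups $\pi_1(M)$ of Theorem \ref{A}, and the groups $F\rtimes_\Phi\Z$ with $\Phi$ exponentially growing, are the groups $G$ of fibred systems.
\end{proposition}

\begin{proof}
All these groups are torsion-free and residually finite.

A free-by-cyclic group is hyperbolic relative to the mapping tori of its maximal polynomially growing subgroups, and those subgroups are finitely generated \cite{DL,Gh,Lev}. The group $\pi_1(M)$ is hyperbolic relative to its maximal graph manifold pieces and the remaining boundary tori of its hyperbolic pieces \cite{Da,BW}. Moreover, $M$ is virtually fibred \cite{Ag,Wi,PW}. The peripheral subgroups of a fibred cover are the mapping tori of the subsurfaces and curves complementary to the pseudo-Anosov pieces of the monodromy. This gives $(S_1)$, also after replacing the monodromy by a power.

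\medskip\noindent\textbf{Case 1: $F$ is free.}
After passing to a power, let $f$ be a completely split relative train track map \cite[Theorem 4.28]{FH}. Let $\Gamma$ be the transition graph of an exponentially growing stratum. It has infinitely many primitive closed paths.

A line preserved by $g\ne1$ determines a fixed point of the lift of an iterate of $f$ that corresponds to $g^{\pm1}$. If this point is not a vertex, it determines the line. A second $g$-invariant line then gives a second fixed point, and hence a non-trivial periodic Nielsen path. Every periodic Nielsen path of $f$ has period one \cite[Lemma 4.13]{FH}. So a closed path is isolated unless its periodic point is a vertex or is fixed by $f$. Only finitely many primitive closed paths are of this kind, which proves $(S_2)$.

Choose two different loops at $v$ with the same length $j$ and the same sign, and let $x,y$ be their labels. They correspond to two crossings of the edge $v$ by $f^j(v)$ in the same direction. Up to the monodromy, $xy^{-1}\in F$ is represented by the circuit running from one crossing to the other. This circuit is legal for the stratum, so it grows exponentially. Parabolic elements of $F$ grow polynomially, and $(S_3)$ follows.

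\medskip\noindent\textbf{Case 2: $F=\pi_1(S)$ with $S$ closed.}
Put a power $h$ of the monodromy in Nielsen--Thurston form, so that it fixes a point $z$ inside a pseudo-Anosov piece. Apply Case 1 to $S\setminus\{z\}$, and attach a $2$-cell along the loop around $z$.

All but finitely many primitive closed paths of $\Gamma$ give a periodic point that forms a fixed point class by itself, of index $\pm1$, for all iterates fixing it. These classes are essential, so they are also classes of iterates of $h$ on the punctured surface. We use the description of such classes in \cite{JG}. Apart from the classes through finitely many periodic points, an essential class is a single interior point of a pseudo-Anosov piece. Such a point is alone in its class for every iterate fixing it, on $S$ as well as on $S\setminus\{z\}$.

So all but finitely many primitive closed paths, which we call good, are matched with closed orbits of the suspension of $h$. By Case 1, this matching comes from an equivariant injection of lines into flow lines in the universal cover of the punctured mapping torus. Dividing by the kernel of the map to $G_0$, we obtain an equivariant injection from the lines of $\Gamma_{G_0}$ over good paths into the flow lines of the universal cover of the closed mapping torus. A non-trivial element of $G_0$ preserves at most one flow line in the image. Hence it preserves at most one line over a good path. As stabilizers of lines are cyclic, each of the finitely many other paths can prevent at most one good path from being isolated. This proves $(S_2)$.

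Finally, a power of the label $g$ of a good isolated path is conjugate into a hyperbolic piece. If it were parabolic, it would be conjugate into a boundary torus, and its centralizer would contain $\Z^2$. But that centralizer preserves the isolated line, so it is cyclic. This proves $(S_3)$.
\end{proof}

\subsection{The Mahler measure of a pair of subgroups}

Let $G_2\le G_1$ be normal subgroups of finite index in $G$, both contained in $G_0$. Let $\mathbb T(G_1)$ be the character torus of $H_1(G_1;\Z)/\mathrm{torsion}$, and let $L$ be the image of $G_2$ in this lattice.

For $\chi\in\mathbb T(G_1)$, the group $G_0$ acts by right translation on the space of functions $\xi$ on $G_0$ with $\xi(gx)=\chi(g)\xi(x)$ for $g\in G_2$. For a matrix $A$ over $\Z G_0$, let $A_\chi$ be the resulting finite matrix. Then $\det(1-A_{1,\chi})=\chi(\Delta)$ for some $\Delta\in\Z[L]$. This element is non-zero, because its part of $\varphi$-degree zero is $1$. Put
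\[
\Mah(G_1,G_2)=\Mah(\Delta).
\]
Since $T$ is a diagonal block of $A_1$, and the other blocks contribute non-negative Mahler measures,
\begin{equation}\label{block}
\Mah(G_1,G_2)\ \ge\ \int_{\mathbb T(G_1)}\log|\det(1-T_\chi)|\,d\chi .
\end{equation}

\begin{proposition}\label{totorsion}
For every $\epsilon>0$ there is a subgroup $G_3\lhd G$ of finite index, contained in $G_2$, with
\[
\log\tors(G_3)\ge\big(\Mah(G_1,G_2)-\epsilon\big)\,[G_2:G_3].
\]
\end{proposition}

\begin{proof}
For a prime $p$, let $G_3$ be the kernel of $G_2\to L/pL$. It is normal in $G$. Put $R=\Z[e^{2\pi i/p},1/p]$. By Shapiro's lemma, $H_1(G_3;\Z[1/p])$ contains the direct sum of the twisted homology groups $H_1(G_2;R_\chi)$, taken over the Galois orbits of characters of $L$ of order $p$.

The determinants of $1-A_{0,\chi}$ and $1-A_{2,\chi}$ are products of factors $1-\chi(y)$. Here $y$ runs through a finite set $Y\subset L$, independent of $p$, on which $\varphi$ is positive. For $\chi\in\Xi_p$ these factors are units of $R$. Filtering the mapping cone by the skeleta of $\Sigma$, we then find that $H_1(G_2;R_\chi)$ is the cokernel of $1-A_{1,\chi}$. It is finite of order $\nu(\chi)$. Now apply Proposition \ref{primes}.
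\end{proof}

\section{Statement of the main technical result}

\begin{theorem}\label{MAIN}
Let $\mathcal D=(G,G_0,f,\Gamma)$ be a fibred system. There is a subgroup $G'\le G_0$ of finite index with the following property. Every subgroup $G_1\lhd G$ of finite index that lies in $G'$ contains a subgroup $G_2\lhd G$ of finite index with
\[
\Mah(G_1,G_2)\ \ge\ [G':G_2].
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}, and of $(a)\Rightarrow(c)$ in Theorem \ref{B}]
Choose a fibred system by Proposition \ref{examples}. By Theorem \ref{MAIN} and Proposition \ref{totorsion}, every subgroup of finite index in $G$ contains a subgroup $G_3\lhd G$ of finite index with
\[
\frac{\log\tors(G_3)}{[G:G_3]}\ge\frac1{2[G:G']}.
\]
The right side does not depend on the given subgroup. Enumerate the non-trivial elements of $G$. By residual finiteness we may choose $G_{(j)}$ inductively as such a subgroup $G_3$, contained in $G_{(j-1)}$ and missing the $j$-th element.
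\end{proof}

\begin{proof}[Proof of $(a)\Rightarrow(b)$ in Theorem \ref{B}]
Put $B=1-A_1$. The operator $1-A_0$ is injective and has Fuglede--Kadison determinant $1$, because after a permutation it is block triangular with diagonal entries $1$ or, up to elementary operations, $1-g$ with $g$ of infinite order. The sum formula for $L^2$-torsion \cite[Theorem 3.35]{Lu02} therefore gives
\[
-\rho^{(2)}(G_0)=\log{\det}_{\mathcal N(G_0)}(B).
\]
For $\eta>0$ and subgroups as in Theorem \ref{MAIN},
\[
\frac1{[G_0:G']}\le\frac{\Mah(G_1,G_2)}{[G_0:G_2]}\le\frac1{2[G_0:G_2]}\int_{\mathbb T(G_1)}\tr\log(\eta+B_\chi^*B_\chi)\,d\chi .
\]
Let $G_1$ run through a residual chain. The norms of the $B_\chi$ are uniformly bounded. For each polynomial $q$, the number $\tr q(B^*_\chi B_\chi)/[G_0:G_2]$ eventually equals $\tr_{\mathcal N(G_0)}q(B^*B)$ for all $\chi$. So the right side tends to $\frac12\tr_{\mathcal N(G_0)}\log(\eta+B^*B)$. Letting $\eta\to0$ and using $\rho^{(2)}(G_0)=[G:G_0]\,\rho^{(2)}(G)$, we get
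\[
-\rho^{(2)}(G)\ge 1/[G:G']>0.\qedhere
\]
\end{proof}

\section{Dehn fillings, horseshoes and finite quotients}

From now on, a fibred system is fixed.

\subsection{Dehn fillings}

By a \emph{filling} we mean a quotient $Q=G_0/\langle\!\langle F_j'\rangle\!\rangle$, where each $F_j'$ is characteristic and of finite index in $F_j$. The map $\varphi$ factors through $Q$. A statement holds for \emph{long} fillings if it holds whenever the $F_j'$ avoid some finite set of non-trivial elements. If there are no peripheral subgroups, then $Q=G_0$. We use the following results.

\begin{enumerate}[label=$(F_\arabic*)$]
\item \cite{Os07,GM,AGM09} If a relatively hyperbolic group is divided by sufficiently deep normal subgroups of its peripheral subgroups, then the peripheral quotients embed, and the resulting group is hyperbolic relative to them. A given finite subset injects, and the cusped spaces are $\delta$-hyperbolic with $\delta$ independent of the filling.

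\item Long fillings $Q$ are hyperbolic, cocompactly cubulated and virtually special, and their quasiconvex subgroups are separable. Indeed, $Q$ is hyperbolic relative to virtually cyclic groups. The $G_0$-conjugates of the $F_j$ form a malnormal family of quasiconvex subgroups of $F$, with finitely many $F$-conjugacy classes. So the image of $F$ in $Q$ is also hyperbolic, by $(F_1)$. Hyperbolic groups that are hyperbolic-by-cyclic are cubulated \cite{DKM}, and the remaining assertions follow from \cite{Ag,HW}.

\item \cite{Wi,AGM16} Let $(H_j)$ be a finite almost malnormal family of quasiconvex subgroups in a virtually special hyperbolic group. There are subgroups $\dot H_j\lhd H_j$ of finite index with the following property. For all $U_j\lhd H_j$ of finite index with $U_j\le\dot H_j$, the quotient by $\langle\!\langle U_j\rangle\!\rangle$ is virtually special, hence residually finite, and the groups $H_j/U_j$ embed in it.

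\item \cite{Os06} A malnormal subgroup whose orbit map to the cusped space is a quasi-isometric embedding can be added to the peripheral structure. This applies to the maximal cyclic subgroup $E(x)$ containing a loxodromic element $x\in G$. If $x\ne1$ lies in a maximal parabolic subgroup that does not contain $s$, then $x^js$ is loxodromic for large $j$.
\end{enumerate}

\subsection{A Schottky group of loops}

Let $v$ be as in $(S_3)$.

\begin{lemma}\label{schottky}
There are two loops of equal length at $v$, with labels $a$ and $b$, and a filling $Q$ as in $(F_2)$, with the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item The elements $a,b$ freely generate a group $P$. Its orbit map to the cusped space of $G$ is a quasi-isometric embedding, and $P$ embeds in $Q$ as a quasiconvex subgroup.
\item For $g\in G\setminus P$, every element of $P\cap gPg^{-1}$ is conjugate in $P$ to a power of $a$ or of $b$.
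\item Let $\ell\subset\Gamma_Q$ be a line preserved by some $q\in P$ with $\varphi(q)>0$. Then $q$ is conjugate in $P$ to a positive word in $a,b$, and $\ell$ lifts to a $q$-invariant line in $\Gamma_{G_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By $(S_3)$ and $(F_4)$, some loop at $v$ has a loxodromic label $x$. Some loop at $v$ has a label $s\notin E(x)$, since otherwise two distinct lines over isolated paths would be preserved by a common non-trivial element. Add $E(x)$ to the peripheral structure. By $(F_4)$, for large $j$ the element $y=x^js$ is loxodromic and has no non-trivial power conjugate into $E(x)$. After taking powers, the two loops have equal length. We return to the original peripheral structure, and put $a=x^m$ and $b=y^m$ with $m$ large.

We build all cusped spaces from generating sets containing the labels of all arrows. Spelling out a bi-infinite reduced word in $a,b$ by these labels gives a path $\Lambda\colon\Z\to G_0$. If $\Lambda$ comes from the axis of $q\in P$ in the Cayley tree of $P$, we call it the axis of $q$. Since $x$ and $y$ are independent loxodromics, these paths are quasigeodesics in the cusped spaces of $G$ and $G_0$, with constants independent of large $m$. By $(F_1)$ and the local-to-global principle, they are also quasigeodesics in the cusped space of a long filling $Q$, with constants independent of $m$ and $Q$. This proves $(1)$.

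For $(2)$, suppose that $q=gq'g^{-1}$, where $q,q'\in P$ and $q$ is not conjugate in $P$ to a power of $a$ or $b$. The axis of $q$ and the $g$-translate of the axis of $q'$ are at Hausdorff distance at most $R$, with $R$ independent of $m$. Each of them runs along a sequence of cosets of $E(x)$ and $E(y)$, for at least $m$ steps along each coset. The $R$-neighbourhoods of two distinct such cosets meet in a set of bounded diameter. So for large $m$ the two sequences of cosets agree. Looking at a place where the sequence changes type, we find $q_1,q_2\in P$ with
\[
gq_1E(x)=q_2E(x),\qquad gq_1E(y)=q_2E(y).
\]
Since $E(x)\cap E(y)=1$, it follows that $g\in P$.

For $(3)$, let $\ell(t)\in Q$ be the position of $\ell$ at time $t$, normalized by $\varphi(\ell(t))=t$. Let $\Lambda$ be the axis of $q$. Distances are taken in the cusped space of $Q$, and all constants below are independent of $m$ and $Q$. Two group elements at distance at most $R$ have $\varphi$-values differing by at most some $\kappa(R)$, as one sees by lifting to $G_0$. On $\Lambda$, the function $\varphi$ is $c$-Lipschitz for some $c$.

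By hyperbolicity there are $R$ and $C$ with the following property. If a path of length $\tau$ stays outside the $R$-neighbourhood of $\Lambda$, then the nearest point projections of its endpoints to $\Lambda$ are at most $\tau/2c+C$ apart. If such a path is a segment of $\ell$ whose endpoints lie within $R'$ of $\Lambda$, then comparing $\varphi$-values gives
\[
\tau\le2\kappa(R')+\tau/2+cC .
\]
Being $q$-invariant, $\ell$ stays at a finite distance from $\Lambda$. The inequality first shows that $\ell$ enters the $R$-neighbourhood, and then, with $R'=R+1$, that its excursions from it are bounded. So $\ell$ lies within a uniform distance $R_0$ of $\Lambda$.

Choose parameters $s(t)$, equivariantly under $q$, with $d(\ell(t),\Lambda(s(t)))\le R_0$. Then $s(t)$ has bounded increments and runs from $-\infty$ to $\infty$, and $\varphi(\Lambda(s(t)))=t+O(1)$. A letter $a^{-1}$ or $b^{-1}$ on $\Lambda$ would be a stretch along which $\varphi$ drops by at least $m$. This is impossible for large $m$, so $q$ is conjugate to a positive word.

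Finally, lift $\ell(t)$ to the element of $G_0$ within $R_0$ of the point $\Lambda(s(t))$ of the axis in $G_0$. In a long filling, balls of any given radius inject. Hence this lift is unique, and consecutive lifts differ by the labels of the arrows of $\ell$. They form the required line.
\end{proof}

\subsection{The horseshoe}

Let $d$ be the constant of Proposition \ref{model}. For a large integer $k>d$, to be fixed in Section 6, put
\begin{equation}\label{words}
u_i=a^k\,b^i\cdot a\,b^{k+i}\,a^{3(d-i)+1}\cdot b^i\,a^k\quad(1\le i\le d),\qquad H=\langle u_1,\dots,u_d\rangle .
\end{equation}
These elements are the labels of loops $\mu_1,\dots,\mu_d$ at $v$. The loops have a common length $n=\varphi(u_i)$, and we denote their signs by $\varepsilon_i$. Thus $\varphi(H)=n\Z$.

The Stallings graph of $H\le P$ is obtained by folding the prefixes $a^kb^i$ together and the suffixes $b^ia^k$ together. It consists of a tree and $d$ arcs labelled by the middle factors in \eqref{words}. Its base point is the midpoint of an unbranched segment labelled $a^{2k}$. In particular, $H$ is free on the $u_i$, and the reduced word of each non-trivial element of $H$ begins with $a^{k}$ or $a^{-k}$.

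\begin{lemma}\label{horseshoe}
For large $k$ the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item $H$ is malnormal in $G$.
\item Let $\ell\subset\Gamma_Q$ be a line preserved by a non-trivial element of $H$. Then $\ell$ is a concatenation of lifts of the $\mu_i$ whose endpoints lie in $H\times\{v\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every immersed loop in the Stallings graph crosses one of the $d$ arcs, so it reads a word $(ab^{k+i}a)^{\pm1}$. This word can be read at only one place in the graph. Hence $H$ is malnormal in $P$, and it contains no conjugate of a non-trivial power of $a$ or $b$. Assertion $(1)$ follows from Lemma \ref{schottky}$(2)$.

Let $h\in H$ preserve $\ell$, with $\varphi(h)>0$. By Lemma \ref{schottky}$(3)$, the immersed loop of $h$ in the Stallings graph is directed. After translating by an element of $H$, we may therefore assume that $h$ is a positive word in the $u_i$. Spelling out $h$ periodically from $(1,v)$ gives an $h$-invariant line $\ell_h\subset\Gamma_{G_0}$.

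The projection of $\ell_h$ to $\Gamma$ contains the $k$-fold repetitions of the loops of $a$ and of $b$. These two loops define different periodic sequences. For large $k$, the projection is therefore none of the finitely many exceptions in $(S_2)$, and so it is isolated. Hence the $h$-invariant lift of $\ell$ provided by Lemma \ref{schottky}$(3)$ equals $\ell_h$.
\end{proof}

\begin{lemma}\label{prescribe}
There is a subgroup $\dot H\lhd H$ of finite index with the following property. If $U\lhd H$ has finite index and $U\le\dot H$, then $U=H\cap G_*$ for some $G_*\lhd G$ of finite index.
\end{lemma}

\begin{proof}
By $(F_4)$ we can add $H$ to the peripheral structure of $G$. This adds the groups $H_j=G_0\cap g_jHg_j^{-1}$ to the peripheral structure of $G_0$, where the $g_j$ represent $G_0\backslash G/H$. Apply $(F_1)$ to this structure, with trivial kernels in the $H_j$. We obtain a filling $Q^+$ as in $(F_2)$, in which the $H_j$ embed as an almost malnormal quasiconvex family.

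Let $\dot H_j$ be given by $(F_3)$, and choose $\dot H$ with $g_j\dot Hg_j^{-1}\le\dot H_j$ for all $j$. Given $U$, apply $(F_3)$ with $U_j=g_jUg_j^{-1}$, and pass to a finite quotient in which all the groups $H_j/U_j$ embed. Its kernel $G_{**}\lhd G_0$ satisfies $H\cap g^{-1}G_{**}g=U$ for every $g\in G$. Let $G_*$ be the intersection of these conjugates.
\end{proof}

\section{Witten deformation and its free term}

\subsection{A Lyapunov class for the horseshoe}

We first construct the cohomology class along which to deform. If $G'\le G_0$ has finite index, then a closed path $\sigma$ in the finite graph $\Gamma'=G'\backslash\Gamma_{G_0}$ determines a conjugacy class in $G'$. So a homomorphism $c\colon G'\to\Z$ assigns to it a number $c(\sigma)$. Let $o\in\Gamma'$ be the image of $(1,v)$. If $H\le G'$, the $\mu_i$ lift to loops at $o$.

\begin{proposition}\label{lyapunov}
For large $k$ there are a subgroup $G'\le G_0$ of finite index containing $H$, and a homomorphism $c\colon G'\to\Z$, with the following properties.
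\begin{enumerate}[label=$(\arabic*)$]
\item Each $\mu_i$ meets $o$ only at its endpoints.
\item Every closed path $\sigma$ in $\Gamma'$ satisfies $c(\sigma)\ge0$. Equality holds if and only if $\sigma$ is, up to rotation, a concatenation of the $\mu_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall find a wall that the horseshoe crosses once every $n$ steps, and that all other closed paths cross less often. We work in a Cayley graph of the hyperbolic group $Q$, for a generating set that contains all labels and satisfies $|\varphi|\le1$. Then $\varphi$ is $1$-Lipschitz, and lines project to geodesics. The constants $r,C_0,C_1,C$ below do not depend on $k$.

\medskip\noindent\textbf{Step 1: A wall.}
By $(F_2)$, the group $Q$ acts properly and cocompactly on a CAT(0) cube complex. After subdivision, $a$ has a combinatorial axis \cite{Hag}. Choose a hyperplane crossed by this axis. Let $\Omega\subset Q$ be the preimage, under an orbit map, of the half-space containing the forward end of the axis. Let $W$ be the stabilizer of that half-space.

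Then $W$ is quasiconvex, $W\Omega=\Omega$, and every edge with exactly one endpoint in $\Omega$ lies within some distance $r$ of $W$. For large $j$ we have $a^j\in\Omega$ and $a^{-j}\notin\Omega$. Hence $W\cap\langle a\rangle=1$, and the points $a^{\pm\infty}$ are not in the limit set of $W$. Since $P$ is quasiconvex, there is $C_0$ such that, for large $k$, the Gromov products satisfy
\begin{equation}\label{gromov}
(q\,|\,w)_1\le C_0\qquad\text{for all $w\in W$ and all $q\in P$ beginning with $a^{\pm k}$.}
\end{equation}
This applies to all non-trivial elements of $H$. Their minimal length in $Q$ tends to infinity with $k$, and so does $n$.

\medskip\noindent\textbf{Step 2: A finite cover.}
This step is a ping-pong argument of the kind used by Gitik \cite{Gi}. Recall the broken geodesic lemma, which provides $C_1$ with the following property. Suppose that a broken geodesic has Gromov products at most $C_0$ at its corners, and that all its segments except possibly the first and last have length at least $3C_1$. Then every geodesic between its endpoints passes within $C_1$ of the corners, in their given order.

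Choose $W'\le W$ of finite index without non-trivial elements of length at most $10n$. By \eqref{gromov}, the lemma applies to alternating products of non-trivial elements of $H$ and $W'$, also after multiplying by elements of $W$ at both ends. It follows that $K=\langle H,W'\rangle$ is the free product $H*W'$, that $K$ is quasiconvex, and that $K\cap W=W'$.

The set $\{g\in Q: d(W,gW)\le3n\}$ is a finite union of double cosets of $W'$. Since $K$ is separable, there is a subgroup $Q'\ge K$ of finite index in $Q$ that meets this set only inside $K$. In particular, $Q'\cap W=W'$. Applying the broken geodesic lemma to normal forms in $K$, we obtain for $g\in Q'$:
\begin{equation}\label{close}
\begin{aligned}
d(W,gW)\le3n&\ \Longrightarrow\ g\in W'HW',\\
d(1,gW)\le3n&\ \Longrightarrow\ g\in HW',\\
d(1,g)\le3n&\ \Longrightarrow\ g\in H.
\end{aligned}
\end{equation}
We call the sets $gW$ with $g\in Q'$ \emph{walls}. They are indexed by $Q'/W'$, and the minimal distance between two distinct walls tends to infinity with $k$.

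Let $G'$ be the preimage of $Q'$ in $G_0$, so that $\Gamma'=Q'\backslash\Gamma_Q$. Assertion $(1)$ follows from the last line of \eqref{close} and from $\varphi(H)=n\Z$.

\medskip\noindent\textbf{Step 3: The class.}
For $x,y\in Q$ put
\[
\omega(x,y)=\sum_{gW'\in Q'/W'}\big(\mathbf 1_{g\Omega}(y)-\mathbf 1_{g\Omega}(x)\big).
\]
Only walls within distance $r$ of a path from $x$ to $y$ contribute, so the sum is finite. It is a $Q'$-invariant cocycle. Hence $\omega(g)=\omega(x,gx)$ is a homomorphism $Q'\to\Z$ that does not depend on $x$. Define
\[
c=\varphi-n\omega .
\]

We claim that $\omega(u_i)=1$, so that $c$ vanishes on $H$. Use the path from $a^{-k}$ to $u_ia^{-k}$ given by the Cayley tree of $P$. It has length $n$ and passes through $1$. By \eqref{close}, only walls $hW$ with $h\in H$ can contribute.

If $h\ne1$ and $q$ is a tree vertex on this path, then $h^{-1}q$ begins with $a^{\pm k}$. So the path is far from $hW$, by \eqref{gromov}. For the same reason, the part of the path after $a^k$ is far from $W$. Thus
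\[
\omega(u_i)=\mathbf 1_\Omega(a^k)-\mathbf 1_\Omega(a^{-k})=1 .
\]

\medskip\noindent\textbf{Step 4: Counting crossings.}
Lift a closed path $\sigma$ of $\Gamma'$ to a line $\ell\subset\Gamma_Q$, parametrized so that $\varphi(\ell(t))=t$. Let $g_\sigma\in Q'$ be the element that shifts $\ell$ by the length $|\sigma|$. Say that $\ell$ \emph{touches} a wall if it comes within $r$ of it.

Walls are uniformly quasiconvex and far apart. So between two touches of the same wall, $\ell$ touches no other wall. Each wall contributes at most $1$ in absolute value to any $\omega(x,y)$. If $\ell$ touches at most one wall, then $\omega(g_\sigma^j)$ is bounded in $j$, and $c(\sigma)=|\sigma|>0$.

Otherwise the touched walls form a bi-infinite sequence $(g_jW)$, which $g_\sigma$ shifts by some $s\ge1$. Then $\omega(g_\sigma)\le s$. Choose touching times $t_j$ with $t_{j+s}=t_j+|\sigma|$. Call the step from $j$ to $j+1$ \emph{short} if $t_{j+1}-t_j\le2n$, and \emph{long} otherwise.

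For a short step, \eqref{close} gives $y_j\in g_jW'$ and $1\ne h_j\in H$ with $y_jh_j\in g_{j+1}W'$. By the broken geodesic lemma, $\ell$ passes within a constant $C$ first of $y_j$ and then of $y_jh_j$ during $[t_j,t_{j+1}]$. Consequently,
\[
\varphi(y_j)\ge t_j-C,\qquad\varphi(y_jh_j)\le t_{j+1}+C,\qquad\varphi(h_j)\ge d(1,h_j)-4C>0 .
\]
Since $\varphi(H)=n\Z$, we get $\varphi(h_j)\ge n$.

By the choice of $W'$, at most one element of $g_jW'$ lies within $2n+C$ of $\ell(t_j)$. Hence $y_{j+s}=g_\sigma y_j$, and $y_{j+1}=y_jh_j$ whenever two consecutive steps are short. A run of $i$ consecutive short steps therefore takes time at least $in-2C$. Together with a following long step, it takes time more than $in-2C+2n>(i+1)n$. So if there is a long step at all, then $|\sigma|>sn$ and $c(\sigma)>0$.

If all steps are short, then $y_0^{-1}g_\sigma y_0=h_0\cdots h_{s-1}\in H$. This element preserves the line $y_0^{-1}\ell$, which also covers $\sigma$. By Lemma \ref{horseshoe}$(2)$, the path $\sigma$ is, up to rotation, a concatenation of the $\mu_i$. Conversely, $c$ vanishes on such paths by Step 3.
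\end{proof}

\subsection{The deformation}

Fix $k$, $G'$ and $c$ as in Proposition \ref{lyapunov}. Represent $c$ by an integer function on the arrows of $\Gamma'$. Its sums over closed paths are non-negative. After adding the coboundary of a shortest path potential, the function itself is non-negative. It lifts to the coboundary $d\psi\ge0$ of a function
\[
\psi\colon G_0\times V\to\Z,\qquad\psi(gx)=\psi(x)+c(g)\quad(g\in G').
\]
We call an arrow \emph{small} if $d\psi=0$ on it, and \emph{large} otherwise. A closed path in $\Gamma'$ consists of small arrows if and only if $c$ vanishes on it.

The \emph{Witten deformation} of $T$ is
\[
T_t=e^{t\psi}\,T\,e^{-t\psi},\qquad t\ge0 .
\]
It multiplies the weight of each arrow $e$ by $e^{-t\,d\psi(e)}$, and it is $G'$-equivariant. Let $G_2\le G_1$ be as in Section 3.2, with $G_1\le G'$. Write $T_{t,\chi}$ for the action of $T_t$ on functions on $G_0\times V$ that transform by $\chi$ under $G_2$. Write $Z_\chi$ for the action of $\sum_i\varepsilon_iu_i$, by right translation, on functions on $G'$ that transform by $\chi$ under $G_2$.

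\begin{proposition}\label{freeterm}
The function $t\mapsto\int_{\mathbb T(G_1)}\log|\det(1-T_{t,\chi})|\,d\chi$ is non-increasing. As $t\to\infty$, it equals
\[
\int_{\mathbb T(G_1)}\log|\det(1-Z_\chi)|\,d\chi+o(1).
\]
\end{proposition}

\begin{proof}
Since $d\psi$ takes non-negative integer values, there is a polynomial $\Theta_\chi$ with $\det(1-T_{t,\chi})=\Theta_\chi(e^{-t})$. For $|z|=1$, conjugation by $z^\psi$ shows that $\Theta_{\chi z^c}(w)=\Theta_\chi(zw)$. By invariance of Haar measure, our function equals
\[
\int_{\mathbb T(G_1)}\int_{S^1}\log|\Theta_\chi(e^{-t}z)|\,dz\,d\chi .
\]
By Jensen's formula and monotone convergence, this decreases to $\int\log|\Theta_\chi(0)|\,d\chi$.

Now $\Theta_\chi(0)=\det(1-T_{\infty,\chi})$, where $T_\infty$ retains only the small arrows. By Proposition \ref{lyapunov}, every closed path of small arrows in $\Gamma'$ passes through $o$. So the block of $T_{\infty,\chi}$ belonging to the vertices not over $o$ is nilpotent. By the same proposition, the loops of small arrows that meet $o$ only at their endpoints are exactly $\mu_1,\dots,\mu_d$. The Schur complement on the vertices over $o$ is therefore $1-Z_\chi$, and $\Theta_\chi(0)=\det(1-Z_\chi)$.
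\end{proof}

\section{Proof of Theorem \ref{MAIN}}

Let $H$ and $G'$ be as in Proposition \ref{lyapunov}, and let $G_1\lhd G$ be a subgroup of finite index contained in $G'$. Put $U_1=\dot H\cap G_1$, with $\dot H$ from Lemma \ref{prescribe}. Let $U_2\le U_1$ be given by Proposition \ref{model}. By Lemma \ref{prescribe} there is $G_*\lhd G$ of finite index with $H\cap G_*=U_2$. Set
\[
G_2=G_1\cap G_* .
\]
Then $G_2$ is normal in $G$, and $H\cap G_2=U_2$.

We combine \eqref{block} with Proposition \ref{freeterm}. Replacing $\chi$ by $\chi z^\varphi$, for $|z|=1$, turns $Z_\chi$ into an operator conjugate to $z^nZ_\chi$. By invariance of Haar measure,
\begin{equation}\label{final}
\Mah(G_1,G_2)\ \ge\ \int_{\mathbb T(G_1)}\int_{S^1}\log|\det(1-zZ_\chi)|\,dz\,d\chi .
\end{equation}

The space on which $Z_\chi$ acts splits, as a representation of $H$, according to the double cosets $G_2gH\subset G'$. Since $G_2$ is normal, there are $[G':G_2]/[H:U_2]$ of them. The summand belonging to $g$ is $\Ind_{U_2}^H\chi^g$, where $\chi^g(u)=\chi(gug^{-1})$. Since $G_1$ is normal, $\chi^g$ is a character of $G_1$, and in particular of $U_1$. So \eqref{modeleq} applies to every summand.

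Thus, for every $\chi$, the inner integral in \eqref{final} is at least
\[
\frac{[G':G_2]}{[H:U_2]}\cdot[H:U_2]=[G':G_2].
\]
This proves Theorem \ref{MAIN}. \qed

\begin{thebibliography}{99}\small
\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem{AGM09} I. Agol, D. Groves, J. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem{AGM16} I. Agol, D. Groves, J. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).
\bibitem{AGHK} N. Andrew, Y. Guerch, S. Hughes, M. Kudlinska, \emph{Homology growth of polynomially growing mapping tori}, preprint (2023).
\bibitem{AOS} G. Avramidi, B. Okun, K. Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).
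\bibitem{Ba} A. Barvinok, \emph{Polynomial time algorithms to approximate permanents and mixed discriminants within a simply exponential factor}, Random Structures Algorithms 14 (1999).
\bibitem{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
\bibitem{BW} H. Bigdely, D. Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013).
\bibitem{BFK} D. Burghelea, L. Friedlander, T. Kappeler, \emph{Torsions for manifolds with boundary and glueing formulas}, Math. Nachr. 208 (1999).
\bibitem{Cl17} M. Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, Q. J. Math. 68 (2017).
\bibitem{Cl21} M. Clay, \emph{Chain flaring and $L^2$-torsion of free-by-cyclic groups}, preprint (2021).
\bibitem{Da} F. Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).
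\bibitem{DKM} F. Dahmani, S. Krishna M S, J. P. Mutanguha, \emph{Hyperbolic hyperbolic-by-cyclic groups are cubulable}, Geom. Topol. 29 (2025).
\bibitem{DL} F. Dahmani, R. Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).
\bibitem{Di} V. Dimitrov, \emph{Convergence to the Mahler measure and the distribution of periodic points for algebraic $\Z^d$-actions}, preprint (2016).
\bibitem{Eg} G. Egorychev, \emph{The solution of van der Waerden's problem for permanents}, Adv. Math. 42 (1981).
\bibitem{FH} M. Feighn, M. Handel, \emph{The recognition theorem for $\mathrm{Out}(F_n)$}, Groups Geom. Dyn. 5 (2011).
\bibitem{Fr} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).
\bibitem{Gh} P. Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023).
\bibitem{Gi} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).
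\bibitem{GM} D. Groves, J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).
\bibitem{Ha} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020).
\bibitem{Hag} F. Haglund, \emph{Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'e. 47 (2023).
\bibitem{HW} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{JG} B. Jiang, J. Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).
\bibitem{Kam} H. Kammeyer, \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.
\bibitem{La} W. Lawton, \emph{A problem of Boyd concerning geometric means of polynomials}, J. Number Theory 16 (1983).
\bibitem{Le14} T. L\^e, \emph{Homology torsion growth and Mahler measure}, Comment. Math. Helv. 89 (2014).
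\bibitem{Le18} T. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018).
\bibitem{Lev} G. Levitt, \emph{Counting growth types of automorphisms of free groups}, Geom. Funct. Anal. 19 (2009).
\bibitem{Liu19} Y. Liu, \emph{Immersing quasi-Fuchsian surfaces of odd Euler characteristic in closed hyperbolic $3$-manifolds}, J. Differential Geom. 111 (2019).
\bibitem{Liu20} Y. Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020).
\bibitem{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{Lu13} W. L\"uck, \emph{Approximating $L^2$-invariants and homology growth}, Geom. Funct. Anal. 23 (2013).
\bibitem{LS} W. L\"uck, T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).
\bibitem{Os06} D. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).
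\bibitem{Os07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem{PW} P. Przytycki, D. Wise, \emph{Mixed $3$-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).
\bibitem{Ra} J. Raimbault, \emph{Exponential growth of torsion in abelian coverings}, Algebr. Geom. Topol. 12 (2012).
\bibitem{SW} D. Silver, S. Williams, \emph{Mahler measure, links and homology growth}, Topology 41 (2002).
\bibitem{Sun} H. Sun, \emph{Virtual homological torsion of closed hyperbolic $3$-manifolds}, J. Differential Geom. 100 (2015).
\bibitem{Ul} D. Ullrich, \emph{An extension of the Kahane--Khinchine inequality in a Banach space}, Israel J. Math. 62 (1988).
\bibitem{Wa} B. Wa{\ss}ermann, \emph{An $L^2$-Cheeger M\"uller theorem on compact manifolds-with-boundary}, arXiv preprint (2020).
\bibitem{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton, 2021.
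\end{thebibliography}

\end{document}
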